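\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\fl}{\mathfrak{l}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Effective cases of the Darmon--Granville theorem]{On the generalized Fermat equation $Ax^6+By^4=Cz^n$ and effective cases of the Darmon--Granville theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A,B,C$ be nonzero integers and let $1/p+1/q+1/r<1$. Darmon and Granville proved that
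\[Ax^p+By^q=Cz^r\]
has finitely many primitive solutions, by an argument that does not bound their size. We give a computable bound, for all coefficients, whenever the signature is a multiple of $(2,4,6)$, $(2,6,6)$, $(3,4,4)$ or $(3,6,6)$. For $AB>0$ we do the same for the signatures $(6,4,n)$, $(6,6,n)$, $(2,12,n)$ and $(2,8,3n)$, where $n$ has a prime factor congruent to $3$ modulo $4$. We deduce effective Mordell for all twisted Fermat curves over $\Q$ of degree divisible by $6$, and we bound the solutions of $F(x,y)=Cz^6$ for many binary forms $F$, including $x^{13}+y^{13}$. The proofs combine totally real Chebyshev covers, abelian surfaces with quaternionic multiplication, and modularity.
\end{abstract}

\maketitle

\section{Introduction}

Fix nonzero integers $A,B,C$ and exponents $p,q,r\ge2$ with $1/p+1/q+1/r<1$. By a theorem of Darmon and Granville~\cite{DG}, the equation
\begin{equation}\label{eq:GFE}
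Ax^p+By^q=Cz^r,\qquad x,y,z\in\Z\setminus\{0\},\quad \gcd(x,y,z)=1
\end{equation}
has finitely many solutions. Their proof rests on Faltings' theorem and gives no way of finding them. Individual equations are solved by descent, by the modular method and by Chabauty's method, none of which is guaranteed to succeed. The work of Best, Dahmen and Freitas~\cite{BDF} on $x^{13}+y^{13}=z^n$ illustrates this well: all three are combined to settle $n=5$ and, under GRH, $n=7$.

A Lean proof of Beal's conjecture was released by OpenAI in December 2026; see the account in~\cite[\S1.3]{Chiba}. We do not use it. Beal's conjecture is the case $A=B=C=1$ and $p,q,r\ge3$. With general coefficients solutions do exist, and the basic problem is to make the Darmon--Granville theorem effective. To our knowledge this has not been done for all coefficients in any signature. We do it for a positive proportion of all signatures.

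Call $(p,q,r)$ \emph{admissible} if, after reordering, it is a componentwise multiple of one of
\[(2,4,6),\qquad(2,6,6),\qquad(3,4,4),\qquad(3,6,6).\]
Here and below, $\kappa$ denotes a computable absolute constant.

\begin{theorem}\label{thm:main}
The solutions of~\eqref{eq:GFE} are bounded by a computable function of $A,B,C,p,q,r$ in each of the following cases.
\begin{itemize}
\item[(a)] The signature $(p,q,r)$ is admissible. In this case
\[\log\max(|Ax^p|,|By^q|,|Cz^r|)\le\kappa\rad(ABC)^{24}+\log|ABC|.\]
\item[(b)] We have $AB>0$, and $(p,q,r)$ is one of
\[(6,4,n),\qquad(6,6,n),\qquad(2,12,n),\qquad(2,8,3n),\]
where $n$ has a prime factor congruent to $3$ modulo $4$.
\end{itemize}
\end{theorem}

The integers $n$ in (b) have density one. Part (a) follows from an inequality of $abc$ type in which the radical is replaced by a divisor of it. Let $\rad_m(a)$ be the product of the primes $\ell$ with $m\nmid\ord_\ell(a)$.

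\begin{theorem}\label{thm:abc}
Let $(p,q,r)$ be admissible. All coprime nonzero integers with $a+b=c$ satisfy
\[\log\max(|a|,|b|,|c|)\le\kappa\bigl(\rad_p(a)\rad_q(b)\rad_r(c)\bigr)^{24}.\]
\end{theorem}

Bounds in terms of the full radical, such as that of Stewart and Yu~\cite{SY}, cannot be used in this way, since the radical includes the unknown primes dividing $xyz$.

Darmon and Granville also treat the equation $F(x,y)=Cz^m$. For it we prove the following.

\begin{theorem}\label{thm:forms}
Let $F\in\Z[x,y]$ be one of the following binary forms:
\begin{itemize}
\item[(a)] a form of degree congruent to $3$ modulo $4$ whose roots are real and distinct;
\item[(b)] $x^r+y^r$, where $r$ is an odd prime and $r\not\equiv1\pmod8$.
\end{itemize}
Then the integer solutions of $F(x,y)=Cz^6$ with $\gcd(x,y)=1$ are bounded by a computable function of $F$ and $C\neq0$.
\end{theorem}

Part (a) applies to a positive proportion of the forms of each such degree. We also obtain effective versions of Faltings' theorem, with no hypothesis on Mordell--Weil ranks.

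\begin{corollary}\label{cor:curves}
Let $a,b,c$ be nonzero integers. There is a computable bound for the heights of the rational points on each of the following curves:
\begin{itemize}
\item[(i)] $ax^n+by^n=c$, where $6\mid n$;
\item[(ii)] $y^2=ax^6+b$ and $y^3=ax^4+b$;
\item[(iii)] $x^n=y^6+b$, where $b>0$ and $n$ has a prime factor congruent to $3$ modulo $4$;
\item[(iv)] $y^6=f(x)$, where $f\in\Z[x]$ has distinct roots, all real, and $\deg f\equiv3\pmod4$.
\end{itemize}
\end{corollary}

The closest earlier work is that of Alp\"oge~\cite{Alpoge}. Following an idea of Frey, Murty and Pasten~\cite{MP} and von K\"anel~\cite{vK} used modularity to bound heights of elliptic curves and of abelian varieties of $\GL_2$-type over $\Q$; see also~\cite{vKK} for coarse moduli schemes. Alp\"oge extended this to totally real fields of odd degree. He observed that it bounds the rational points of complete curves carrying a family of such varieties, and he treated the curves $x^6+4y^3=a^2$ by means of the triangle group $(3,6,6)$. The use of cocompact triangle groups for effective bounds is thus his idea, and his main theorem is an input to Theorems~\ref{thm:main}(b) and~\ref{thm:forms}.

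We add two steps. First, a solution of~\eqref{eq:GFE} only gives a point on a coarse Atkin--Lehner quotient of a Shimura curve. We pass from this point to a variety of $\GL_2$-type by the twisting method of Ribet~\cite{Ribet} and Pyle~\cite{Pyle}, keeping control of the conductor. Second, we reach the non-admissible signatures in Theorem~\ref{thm:main}(b) through a Chebyshev cover whose fibres above solutions are totally real. Passing to a cover and then forgetting branch points is a device of Bogomolov and Tschinkel~\cite{BT}, and related factorizations appear in~\cite{AS}.

We fall short of a general effective Darmon--Granville theorem. In particular, we treat no signature consisting of three primes.

Section~\ref{sec:reduction} reduces all the results to one statement about the signature $(2,4,6)$. Section~\ref{sec:Frey} attaches an abelian surface to a point of that signature, Section~\ref{sec:twist} twists it into a variety of $\GL_2$-type, and Section~\ref{sec:heights} bounds its height. Section~\ref{sec:limits} explains where the method stops.

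\subsection*{Tool and computational resource disclosure}
This paper was written by an AI system. No step of the proofs depends on a computer calculation.

\subsection*{Notation and conventions}
The value of $\kappa$ may change from one occurrence to the next. We write $h$ for the absolute logarithmic Weil height and $h_F$ for the stable Faltings height. The letter $S$ denotes a finite set of rational primes. A prime $\fl$ of a number field is \emph{outside $S$} if it lies above no member of $S$. We put $\ord_\fl^+=\max(0,\ord_\fl)$. An abelian variety $V/K$ is of \emph{$\GL_2$-type} if $\End_K(V)\otimes\Q$ contains a number field of degree $\dim V$; in our applications this field is cyclotomic.

We freely use two standard facts. The extensions of a given number field that have bounded degree and are unramified outside $S$ form a finite computable set (Hermite). For a given nonconstant rational function $\varphi$, a bound for $h(\varphi(s))$ gives a computable bound for $h(s)$, and conversely.

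\section{Reduction to the signature $(2,4,6)$}\label{sec:reduction}

Let $K$ be a number field. We say that $t\in K\setminus\{0,1\}$ has \emph{signature $(p,q,r)$ outside $S$} if
\[p\mid\ord_\fl^+(t),\qquad q\mid\ord_\fl^+(1-t),\qquad r\mid\ord_\fl^+(1/t)\]
for every prime $\fl$ of $K$ outside $S$. In this section we deduce the results of the introduction from the following theorem.

\begin{theorem}\label{thm:core}
Let $K$ be a totally real field of odd degree, and let $t\in K$ have an admissible signature outside $S$. Then $h(t)$ is bounded by a computable function of $K$ and $S$. If $K=\Q$, then $h(t)\le\kappa R^{24}$, where $R=\prod_{\ell\in S}\ell$.
\end{theorem}

\begin{lemma}\label{lem:246}
It suffices to prove Theorem~\ref{thm:core} for the signature $(2,4,6)$.
\end{lemma}

\begin{proof}
We may replace the entries of a signature by divisors. We may also permute them, using the M\"obius transformations that permute $0,1,\infty$; this changes $h(t)$ by a bounded amount.

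Suppose that $t\neq1/2$ has signature $(a,a,b)$ outside $S$, and put $t'=(2t-1)^2$. Since $1-t'=4t(1-t)$, the number $t'$ has signature $(2,a,2b)$ outside $S\cup\{2\}$. Moreover $h(t)\le h(t')+\kappa$. This gives the reductions
\[(4,4,3)\to(2,4,6),\qquad(6,6,3)\to(2,6,6),\qquad(6,6,2)\to(2,6,4).\qedhere\]
\end{proof}

\subsection{Admissible signatures}
Let $a+b=c$ be as in Theorem~\ref{thm:abc}. Then $t=a/c$ has signature $(p,q,r)$ outside the set of primes dividing $\rad_p(a)\rad_q(b)\rad_r(c)$, and $\log\max(|a|,|b|,|c|)\le h(t)+\log2$. So Theorem~\ref{thm:abc} follows from Theorem~\ref{thm:core}.

Now let $(x,y,z)$ solve~\eqref{eq:GFE}. No prime divides all of $x,y,z$, so
\begin{equation}\label{eq:gcd}
\gcd(Ax^p,By^q,Cz^r)\mid ABC.
\end{equation}
Dividing the equation by this gcd gives coprime integers $a+b=c$ for which $\rad_p(a)\rad_q(b)\rad_r(c)$ divides $\rad(ABC)$. This proves Theorem~\ref{thm:main}(a).

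\subsection{A totally real cover}
Let $n$ be an odd prime. Put $\theta_k=2\cos(2\pi k/n)$ and $\theta=\theta_1$. Let $D_n\in\Z[X]$ be the monic polynomial with $D_n(u+u^{-1})=u^n+u^{-n}$. Then
\begin{equation}\label{eq:cheb}
D_n(X)\pm2=(X\pm2)\prod_{k=1}^{(n-1)/2}(X\pm\theta_k)^2.
\end{equation}
The $n+1$ numbers $\pm2,\pm\theta_k$ are the values of $\zeta+\zeta^{-1}$ with $\zeta^{2n}=1$. They therefore remain distinct modulo every prime not dividing $2n$.

\begin{proposition}\label{prop:cheb}
Let $p,q$ be even, let $r=mn$, and assume $AB>0$. Let $S$ be the set of primes dividing $2nABC$. Given a solution of~\eqref{eq:GFE}, put
\[\tau=2\,\frac{Ax^p-By^q}{Ax^p+By^q}.\]
Then $D_n(X)-\tau$ has a root $s$ with the following properties.
\begin{itemize}
\item[(i)] The field $K=\Q(\theta,s)$ is totally real and unramified outside $S$. The degree $[K:\Q(\theta)]$ is odd and at most $n$.
\item[(ii)] The numbers
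\[t_1=\frac{(2-\theta)(s+2)}{4(s-\theta)},\qquad t_2=\frac{s-2}{\theta-2}\]
have signatures $(p,q,q/2)$ and $(q,q/2,m)$, respectively, outside $S$.
\end{itemize}
\end{proposition}

\begin{proof}
As $Ax^p$ and $By^q$ have the same sign, $-2<\tau<2$. Writing $\tau=2\cos\phi$, we see that the roots of $D_n(X)-\tau\in\Q[X]$ are the real numbers $2\cos((\phi+2\pi k)/n)$. So each root is totally real. Since $n$ is odd, the polynomial has an irreducible factor of odd degree over $\Q(\theta)$. Let $s$ be a root of such a factor.

The field $M=\Q(\sqrt A,\sqrt{-B},\zeta_n)$ is unramified outside $S$. In it consider
\[\alpha_\pm=\sqrt A\,x^{p/2}\pm\sqrt{-B}\,y^{q/2},\qquad u=\alpha_+/\alpha_-.\]
The integers $\alpha_\pm$ are coprime outside $S$ and their product is $Cz^{mn}$. Hence $n$ divides the valuation of $u$ at every prime outside $S$, and $M(u^{1/n})$ is unramified outside $S$. Since $u+u^{-1}=\tau$, we have $s=w+w^{-1}$ for some $n$-th root $w$ of $u$. So $K\subset M(u^{1/n})$, which proves (i).

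For (ii), note that $s\notin\{2,-2,\theta\}$ because $\tau\neq\pm2$. We have
\[\tau+2=\frac{4Ax^p}{Cz^{mn}},\quad\tau-2=-\frac{4By^q}{Cz^{mn}},\quad
1-t_1=\frac{(2+\theta)(s-2)}{4(s-\theta)},\quad1-t_2=\frac{s-\theta}{2-\theta}.\]
Let $v$ be the valuation at a prime of $K$ outside $S$. The numbers $2$ and $2\pm\theta$ are units at $v$, and at most one of $v(x),v(y),v(z)$ is positive.

If $v(z)>0$, then $v(\tau)=-mn\,v(z)$, so $v(s)=-m\,v(z)$. Thus $t_1$ and $1-t_1$ are units at $v$, while $v(t_2)=v(1-t_2)=-m\,v(z)$.

If $v(z)=0$, then $v(s)\ge0$, and at most one of the numbers $s\pm2$, $s\pm\theta_k$ has positive valuation. By~\eqref{eq:cheb},
\[v(s+2)\in\{0,p\,v(x)\},\qquad v(s-2)\in\{0,q\,v(y)\},\qquad v(s-\theta)\in\{0,\tfrac q2v(y)\}.\]
In both cases the required divisibilities hold.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Replacing $z$ by a power, we may assume that $n$ is a prime congruent to $3$ modulo $4$. Then $[\Q(\theta):\Q]=(n-1)/2$ is odd. So the field $K$ of Proposition~\ref{prop:cheb} is totally real of odd degree, and it belongs to a finite computable list.

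For the signatures $(6,4,n)$, $(6,6,n)$ and $(2,12,n)$, the number $t_1$ has signature $(6,4,2)$, $(6,6,3)$ and $(2,12,6)$, respectively. For $(2,8,3n)$, the number $t_2$ has signature $(8,4,3)$. All four are admissible. Theorem~\ref{thm:core} therefore bounds $h(s)$, and hence the height of $(\tau+2)/4=Ax^p/Cz^r$. By~\eqref{eq:gcd}, this bounds the solution.
\end{proof}

\subsection{Binary forms and curves}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
We first find a totally real field $K$ of odd degree, coprime factors $G,Q\in K[x,y]$ of $F$ with $\deg G=1$ and $\deg Q=k\in\{2,4\}$, and an identity
\begin{equation}\label{eq:GQ}
Q=\alpha H^2+\beta G^k,\qquad\alpha,\beta\in K^*,\quad H\in K[x,y].
\end{equation}
When $k=2$, such an identity always exists: complete the square, noting that $Q$ is squarefree and prime to $G$.

In case (a), let $K$ be the fixed field of a Sylow $2$-subgroup of the Galois group of $F$. The orbits of this subgroup on the roots have $2$-power lengths, whose sum is $3$ modulo $4$. So there are three fixed roots, or one fixed root and an orbit of length $2$. Either way we obtain $G$ and a quadratic $Q$.

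In case (b), let $K$ be the largest subfield of $\Q(\zeta_r)$ of odd degree. It is totally real and has index $k\in\{2,4\}$. Take $G=x+y$, and let $Q$ be the norm of $x+\zeta_ry$ to $K$. If $k=4$, then $Q$ is symmetric, so it is a quadratic form in $G^2$ and $xy$. The coefficient of $(xy)^2$ is $Q(1,-1)\neq0$. Completing the square gives~\eqref{eq:GQ}, with $\beta\neq0$ because $Q$ is squarefree. For $r=13$ this is the identity used in~\cite[\S2]{BDF}.

Choose $S$ so that, outside $S$, the forms $G$, $Q$, $H$ and $F/GQ$ are integral, and $C$, $\alpha$, $\beta$ and the pairwise resultants of $G$, $Q$ and $F/GQ$ are units. Let $(x,y,z)$ be a solution. Apart from finitely many computable pairs $(x,y)$, we have $F(x,y)H(x,y)\neq0$. Outside $S$, the values $G(x,y)$ and $Q(x,y)$ are coprime and have valuations divisible by $6$. By~\eqref{eq:GQ}, the number
\[t=\alpha H(x,y)^2/Q(x,y)\]
has the admissible signature $(2,6k,6)$ outside $S$. It is a nonconstant rational function of $x/y$, so Theorem~\ref{thm:core} bounds $h(x/y)$.
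\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
We may discard the points with $xy=0$. For the three curves in (i) and (ii), take $t=ax^n/c$, $-ax^6/b$ and $-ax^4/b$. Outside the primes dividing the coefficients, these have signatures $(n,n,n)$, $(6,2,6)$ and $(4,3,4)$, so Theorem~\ref{thm:core} applies.

In (iii), write $y=Y/Z$ in lowest terms. The positive integer $Y^6+bZ^6=Z^6x^n$ is prime to $Z$, hence is an $n$-th power. Apply Theorem~\ref{thm:main}(b).

In (iv), write $x=X/Z$ in lowest terms and let $F$ be the homogenization of $f$. The valuation of $F(X,Z)=Z^{\deg f}y^6$ is divisible by $6$ at every prime not dividing the leading coefficient of $f$. So $F(X,Z)=Cz^6$ with $C$ in a finite computable set. Apply Theorem~\ref{thm:forms}(a).
\end{proof}

\subsection*{Overview of proof ingredients}
It remains to prove Theorem~\ref{thm:core} for the signature $(2,4,6)$. We attach to $t$ an abelian surface $J$ whose Faltings height controls $h(t)$. Unlike a Frey elliptic curve, $J$ has potentially good reduction everywhere. The divisibility conditions on $t$ will therefore bound its conductor in characteristic zero, and no level lowering is needed. We show that $J$ is a geometric factor of a variety of $\GL_2$-type over $K$ of controlled dimension and conductor. Modularity bounds the height of the latter.

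\section{A Frey abelian surface}\label{sec:Frey}

Let $\BB$ be the quaternion algebra over $\Q$ of discriminant $6$, and let $\calO$ be a maximal order. A \emph{QM surface} is an abelian surface $J$ with an embedding $\calO\to\End(J)$. We recall some standard facts; see~\cite{Buzzard} and~\cite[\S\S2--3]{Elkies}.

A QM surface in characteristic zero admits a principal polarization. Over a number field it has potentially good reduction at every prime. Over $\overline\Q$, it is either simple with endomorphism algebra $\BB$, or isogenous to the square of a CM elliptic curve.

For $d\mid6$, let $\mathfrak d$ be the two-sided ideal of $\calO$ of reduced norm $d$. The Atkin--Lehner involution $w_d$ sends $J$ to $J/J[\mathfrak d]$, and the quotient map is an $\calO$-linear isogeny of degree $d^2$. Let $X^*/\Q$ be the quotient of the coarse moduli curve of QM surfaces by these involutions. Over $\mathbb C$ it is the quotient of the upper half plane by the $(2,4,6)$ triangle group. Its three elliptic points have distinct orders and so are rational. We identify $X^*$ with $\PP^1_\Q$, placing the points of orders $2,4,6$ at $0,1,\infty$.

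Let $Y/\Q$ be the fine moduli curve of QM surfaces with full level $5$ structure. It is smooth and projective. The map $\pi\colon Y\to X^*=\PP^1$ is branched exactly above $0,1,\infty$, where all ramification indices equal $2,4,6$, respectively. Put $d_0=(\deg\pi)!$. Fix a finite set $S_0$ containing all primes up to $\max(5,d_0)$, such that $\pi$ extends to a finite cover of $\PP^1_{\Z[1/S_0]}$ that is \'etale away from the three sections and tamely ramified along them. All these data are absolute.

From now on, $t\in K$ has signature $(2,4,6)$ outside $S$. Let $L/K$ be the Galois extension generated by the points of $\pi^{-1}(t)$. Choose one of these points, and let $J/L$ be the corresponding QM surface.

\begin{lemma}\label{lem:L}
We have $[L:K]\le d_0$, and $L/K$ is unramified outside $S\cup S_0$. The surface $J/L$ has good reduction away from $5$, and it has good reduction everywhere over $L(J[3])$.
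\end{lemma}

\begin{proof}
The degree bound is clear. The ramification statement is the Chevalley--Weil step of~\cite[\S3]{DG}, which we recall. Let $\fl$ be outside $S\cup S_0$. If $t$ does not reduce to $0,1$ or $\infty$, the cover is \'etale along $t$. Otherwise, by Abhyankar's lemma, it is given \'etale locally by extracting a square root of $t$, a fourth root of $1-t$, or a sixth root of $1/t$. The valuation of the radicand is divisible by the index, so the extension is unramified at $\fl$.

The inertia groups act on the Tate modules of $J$ through finite groups. An element of finite order in $\GL_4(\Z_\ell)$ that is trivial modulo an odd prime $\ell$ is trivial. Since $J[5]\subset J(L)$, the last assertion follows from the criterion of N\'eron--Ogg--Shafarevich.
\end{proof}

\begin{lemma}\label{lem:compare}
We have $h(t)\le\kappa\max(1,h_F(J))$.
\end{lemma}

\begin{proof}
Fix a finite cover $Y'\to Y$ on which the universal principally polarized surface has a theta structure of level $4$. The theta constants define a morphism from the projective curve $Y'$ to a projective space. It is nonconstant on every component, because the family is not isotrivial, and so it pulls $\calO(1)$ back to an ample bundle. Comparing the heights attached to this fixed morphism and to $Y'\to\PP^1$ gives $h(t)\le\kappa\max(1,h_\Theta(J))$, where $h_\Theta$ is the theta height. Pazuki's explicit comparison~\cite[Corollary 1.3]{Pazuki} gives $h_\Theta(J)\le\kappa\max(1,h_F(J))$.
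\end{proof}

Every conjugate ${}^\sigma J$, for $\sigma\in\Gal(L/K)$, has its $5$-torsion defined over $L$. By~\cite[Theorem 2.4]{Silverberg}, all homomorphisms between these conjugates are therefore defined over $L$.

\section{Twisting to $\GL_2$-type}\label{sec:twist}

In this section we assume that $J$ is geometrically simple.

\subsection{The obstruction and its splitting}
Each ${}^\sigma J$ defines the same point $t$ of $X^*$ as $J$. So there is an $\calO$-linear isogeny
\[\mu_\sigma\colon{}^\sigma J\to J,\qquad\deg\mu_\sigma=d_\sigma^2,\quad d_\sigma\mid6.\]
We take $\mu_1=1$. The centralizer of $\BB$ in $\End(J)\otimes\Q$ is $\Q$, so
\[c(\sigma,\tau)=\mu_\sigma\circ{}^\sigma\mu_\tau\circ\mu_{\sigma\tau}^{-1}\]
is a $2$-cocycle on $\Gal(L/K)$ with values in $\Q^*$. Multiplication by $c$ has degree $c^4$. Hence
\begin{equation}\label{eq:cocycle}
c(\sigma,\tau)=\epsilon(\sigma,\tau)\sqrt{d_\sigma}\sqrt{d_\tau}\big/\sqrt{d_{\sigma\tau}},
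\end{equation}
where $\epsilon$ is a normalized cocycle with values in $\{\pm1\}$.

Let $U$ be the group of roots of unity of $2$-power order, with trivial Galois action. Tate's theorem states that $H^2(G_k,\Q/\Z)=0$ for every number field or $p$-adic field $k$; see~\cite[\S6]{Serre}. So there is a locally constant map $\beta\colon G_K\to U$ with
\begin{equation}\label{eq:split}
\epsilon(\sigma,\tau)=\beta(\sigma)\beta(\tau)\beta(\sigma\tau)^{-1}.
\end{equation}
We call such a map a \emph{splitting}. The ratio of two splittings is a character, and so is $\beta^2$. For $\tau\in G_L$ we have $\beta(\sigma\tau)=\beta(\sigma)\beta(\tau)=\beta(\tau\sigma)$. Thus $\beta|_{G_L}$ is a character invariant under conjugation by $G_K$. It cuts out a field $L_\beta$ that is Galois over $K$ and has $2$-power degree over $L$, and $\beta$ factors through $\Gal(L_\beta/K)$.

Let $E$ be the cyclotomic field generated by $\zeta_{24}$ and the values of $\beta$.

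\begin{proposition}\label{prop:GL2}
There is an abelian variety $V/K$ of dimension $[E:\Q]$, with $E\subset\End_K(V)\otimes\Q$, which is isogenous over $L_\beta$ to a power of $J$.
\end{proposition}

\begin{proof}
We work up to isogeny. The variety $J\otimes E\sim J^{[E:\Q]}$ over $L_\beta$ carries an action of $\BB\otimes E$. The field $E$ contains $\sqrt2$ and $\sqrt3$. For $\sigma\in\Gal(L_\beta/K)$ put
\[\nu_\sigma=\mu_\sigma\otimes\bigl(\beta(\sigma)\sqrt{d_\sigma}\bigr)^{-1}\colon\ {}^\sigma J\otimes E\to J\otimes E.\]
By~\eqref{eq:cocycle} and~\eqref{eq:split}, we have $\nu_\sigma\circ{}^\sigma\nu_\tau=\nu_{\sigma\tau}$. Descent up to isogeny~\cite[Theorem 8.2]{Ribet} gives an abelian variety $V'/K$ that becomes isogenous to $J\otimes E$ over $L_\beta$. It is the image of the idempotent obtained by averaging the $\nu_\sigma$ on the Weil restriction of $J\otimes E$. The $\nu_\sigma$ commute with $\BB\otimes E$, so this algebra acts on $V'$ over $K$.

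Since $\Q(i)\subset E$ splits $\BB$, we have $\BB\otimes E\simeq M_2(E)$. Hence $V'\sim V^2$ over $K$, where $E$ acts on $V$ and $\dim V=[E:\Q]$. As $J$ is simple, $V$ is isogenous over $L_\beta$ to a power of $J$.
\end{proof}

\subsection{The conductor over $\Q$}
Let $K=\Q$ and $R=\prod_{\ell\in S}\ell$. We now choose the splitting with care.

\begin{lemma}\label{lem:beta}
There is a splitting $\beta$ such that:
\begin{itemize}
\item[(i)] $L_\beta/\Q$ is unramified outside $S\cup S_0$ and tamely ramified outside $S_0$;
\item[(ii)] its ramification indices at the primes in $S_0$ are at most $\kappa$;
\item[(iii)] $[L_\beta:\Q]\le\kappa R$.
\end{itemize}
\end{lemma}

\begin{proof}
For each prime $\ell$, choose a splitting $\beta_\ell$ of the restriction of $\epsilon$ to $G_{\Q_\ell}$. If $\ell\notin S\cup S_0$, this restriction is unramified. Since $H^2(\widehat\Z,U)=0$, we can then take $\beta_\ell$ trivial on the inertia group $I_\ell$. For $\ell\in S_0$, only finitely many restrictions can occur, because $\Q_\ell$ has finitely many extensions of degree at most $d_0$. We fix a splitting for each of them once and for all.

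Let $\beta'$ be any global splitting. The local characters $\beta_\ell/\beta'$ are unramified for almost all $\ell$. By class field theory for $\Q$, there is a character $\chi\colon G_\Q\to U$ that agrees with $\beta_\ell/\beta'$ on $I_\ell$ for every $\ell$. Put $\beta=\chi\beta'$, so that $\beta=\beta_\ell$ on $I_\ell$.

This gives (ii) and the first half of (i). A prime outside $S_0$ is odd and exceeds $d_0$, so it does not divide $[L_\beta:\Q]$. This gives the second half of (i). By (i) and (ii), the Dirichlet character $\beta^2$ has conductor at most $\kappa R$, hence order at most $\kappa R$. This gives (iii).
\end{proof}

\begin{proposition}\label{prop:modular}
For this splitting, $J$ is an isogeny factor of $J_1(N)$ over $L_\beta$, for some $N\le\kappa R^2$.
\end{proposition}

\begin{proof}
Let $V$ be as in Proposition~\ref{prop:GL2}. By Ribet~\cite{Ribet} and Khare--Wintenberger~\cite[Corollary 10.2]{KW}, every abelian variety of $\GL_2$-type over $\Q$ is isogenous to a power of the factor $A_f$ of $J_1(N)$ attached to a newform $f$ of weight $2$ and some level $N$. So $J$ is a factor of $J_1(N)$ over $L_\beta$. By Carayol~\cite{Carayol}, the level $N$ is the conductor of the compatible system of two-dimensional representations attached to $f$.

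By Lemma~\ref{lem:L}, the variety $V$ has good reduction over $L_\beta$ away from $5$, and everywhere over $L_\beta(J[3])$. Now apply Lemma~\ref{lem:beta}. For $\ell\notin S\cup S_0$ the system is unramified, so $\ell\nmid N$. For $\ell\in S\setminus S_0$ it is tamely ramified, so $\ord_\ell(N)\le2$. For $\ell\in S_0$, inertia acts through a group of order at most $\kappa$. This bounds the different of the corresponding local extension, and hence $\ord_\ell(N)$, by an absolute constant.
\end{proof}

\section{Height bounds}\label{sec:heights}

We pass from an abelian variety to its factors by the following lemma, as is done in~\cite{vK} and~\cite{Alpoge}.

\begin{lemma}\label{lem:factor}
Let $W$ be an abelian variety of dimension $g$ over a number field $M$ of degree $D$. If $J$ is an isogeny factor of $W$ over $M$, then
\[h_F(J)\le h_F(W)+\kappa g^5\log(2g)+\kappa g^3\log\bigl(2D\max(1,h_F(W))\bigr).\]
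\end{lemma}

\begin{proof}
Write $W\sim J\times J'$ over $M$. By Gaudron--R\'emond~\cite[Theorem 1.4]{GR1}, there is an isogeny $W\to J\times J'$ of degree at most
\[\delta=\Bigl((14g)^{64g^2}D\max(h_F(W),\log D,1)^2\Bigr)^{2^{10}g^3}.\]
Hence $h_F(J)+h_F(J')\le h_F(W)+\frac12\log\delta$. Bost's inequality~\cite[Corollary 8.4]{GR2} gives $h_F(J')\ge-\kappa g$.
\end{proof}

By Lemmas~\ref{lem:246} and~\ref{lem:compare}, Theorem~\ref{thm:core} will follow once we bound $h_F(J)$.

\subsection{The CM case}
Suppose that $J$ is not geometrically simple. Its endomorphisms are defined over $L$, so $J$ is isogenous over $L$ to $E_0^2$ for a CM elliptic curve $E_0/L$. The CM order of $E_0$ has class number at most $d_0[K:\Q]$. By the effective solution of the class number problem due to Goldfeld, Gross and Zagier (see~\cite{Oesterle}), the invariant $j(E_0)$ lies in a finite computable set depending only on $[K:\Q]$. Lemma~\ref{lem:factor} now bounds $h_F(J)$ in terms of $[K:\Q]$ alone.

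In the remaining two cases, $J$ is geometrically simple.

\subsection{The case $K=\Q$}
Let $N\le\kappa R^2$ be as in Proposition~\ref{prop:modular}. Javanpeykar~\cite[Theorem 1.1.1]{Jav} proved that the Jacobian of a curve of genus $g\ge1$ with a Belyi map of degree $d$ has Faltings height at most $13\cdot10^6gd^5$. The map $X_1(N)\to X(1)$ is a Belyi map of degree at most $N^2$, and the genus of $X_1(N)$ is at most $N^2$. Therefore
\[\dim J_1(N)\le\kappa R^4,\qquad h_F(J_1(N))\le\kappa R^{24}.\]
Apply Lemma~\ref{lem:factor} with $W=J_1(N)$ and $M=L_\beta$, so that $D\le\kappa R$. We obtain
\[h_F(J)\le\kappa R^{24}+\kappa R^{20}\log(2R)\le\kappa R^{24}.\]

\subsection{The case of odd degree}
Here we use the following result, whose proof gives a computable bound for the Faltings heights of the varieties concerned.

\begin{theorem}[Alp\"oge {\cite[Theorem 1.1]{Alpoge}}]\label{thm:Alpoge}
There is an algorithm which, given an integer $g\ge1$, a totally real field $K$ of odd degree and a finite set $T$ of places of $K$, outputs the $g$-dimensional abelian varieties of $\GL_2$-type over $K$ with good reduction outside $T$.
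\end{theorem}

Fix $K$ and $S$. By Lemma~\ref{lem:L}, the pair $(L,\epsilon)$ belongs to a finite computable list. For each pair in the list we can find a splitting $\beta$, by searching through the finite Galois extensions of $K$ containing $L$ and the $U$-valued functions on their Galois groups. The search terminates by Tate's theorem.

These splittings are chosen independently of $t$. So the fields $E$ and $L_\beta$ also belong to a finite computable list. The variety $V$ of Proposition~\ref{prop:GL2} has dimension $[E:\Q]$. By Lemma~\ref{lem:L}, it has good reduction away from $5$ and the primes that ramify in $L_\beta/K$. Theorem~\ref{thm:Alpoge} thus gives a computable bound for $h_F(V)$. Lemma~\ref{lem:factor}, with $W=V$ and $M=L_\beta$, gives one for $h_F(J)$.

This proves Theorem~\ref{thm:core}, and with it all the results stated in the introduction.

\section{Limits of the method}\label{sec:limits}

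The remarks in this section are not used in the proofs.

\subsection{Other signatures}
Every hyperbolic triangle group has a hypergeometric family of abelian varieties with potentially good reduction outside a fixed set of primes. In general, however, some Galois conjugate of its monodromy is unitary. The associated two-dimensional representations should then come from Hilbert modular forms of partial weight one. These do not occur in the Jacobians of modular or Shimura curves, which are the source of the bounds in Section~\ref{sec:heights}. The Frey varieties of Darmon's program~\cite{Darmon} do have parallel weight two, but their conductors involve primes dividing the unknowns. Proposition~\ref{prop:cheb} avoids both difficulties by changing the signature before a Frey variety is attached.

\subsection{Signs and parity}
The hypothesis $AB>0$ is used only to make the field in Proposition~\ref{prop:cheb} totally real. The congruence conditions in Theorems~\ref{thm:main}(b) and~\ref{thm:forms} serve only to produce a field of odd degree, over which weight two Hilbert newforms are known to give abelian varieties. An extension of Theorem~\ref{thm:Alpoge} to all totally real fields would give Theorem~\ref{thm:main}(b) for every $n$ with an odd prime factor. It would also give Theorem~\ref{thm:forms} for all forms of degree at least $3$ with distinct real roots, and for $x^r+y^r$ with $r$ any odd prime. We do not know how to prove such an extension.

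\begin{thebibliography}{99}

\bibitem{Alpoge} L. Alp\"oge, \emph{Modularity and effective Mordell I}, arXiv:2109.07917.

\bibitem{AS} S. Anni and S. Siksek, \emph{Modular elliptic curves over real abelian fields and the generalized Fermat equation $x^{2\ell}+y^{2m}=z^p$}, Algebra Number Theory 10 (2016).

\bibitem{BDF} A. J. Best, S. R. Dahmen and N. Freitas, \emph{On the generalized Fermat equation $x^{13}+y^{13}=z^n$}, arXiv preprint, October 2025.

\bibitem{BT} F. Bogomolov and Yu. Tschinkel, \emph{Unramified correspondences}, Contemp. Math. 300 (2002).

\bibitem{Buzzard} K. Buzzard, \emph{Integral models of certain Shimura curves}, Duke Math. J. 87 (1997).

\bibitem{Carayol} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem{Chiba} F. Chiba, \emph{The generalized Fermat equation $x^4+y^5=z^p$}, arXiv:2612.45399.

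\bibitem{Darmon} H. Darmon, \emph{Rigid local systems, Hilbert modular forms, and Fermat's last theorem}, Duke Math. J. 102 (2000).

\bibitem{DG} H. Darmon and A. Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. 27 (1995).

\bibitem{Elkies} N. D. Elkies, \emph{Shimura curve computations}, Lecture Notes in Comput. Sci. 1423, Springer, 1998.

\bibitem{GR1} \'E. Gaudron and G. R\'emond, \emph{Polarisations et isog\'enies}, Duke Math. J. 163 (2014).

\bibitem{GR2} \'E. Gaudron and G. R\'emond, \emph{Th\'eor\`eme des p\'eriodes et degr\'es minimaux d'isog\'enies}, Comment. Math. Helv. 89 (2014).

\bibitem{Jav} A. Javanpeykar, \emph{Polynomial bounds for Arakelov invariants of Belyi curves}, Algebra Number Theory 8 (2014).

\bibitem{vK} R. von K\"anel, \emph{The effective Shafarevich conjecture for abelian varieties of $\GL_2$-type}, Forum Math. Sigma 9 (2021).

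\bibitem{vKK} R. von K\"anel and A. Kret, \emph{Integral points on coarse Hilbert moduli schemes}, arXiv:2307.06944.

\bibitem{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. 178 (2009).

\bibitem{MP} M. R. Murty and H. Pasten, \emph{Modular forms and effective Diophantine approximation}, J. Number Theory 133 (2013).

\bibitem{Oesterle} J. Oesterl\'e, \emph{Nombres de classes des corps quadratiques imaginaires}, S\'eminaire Bourbaki, exp. 631, Ast\'erisque 121--122 (1985).

\bibitem{Pazuki} F. Pazuki, \emph{Theta height and Faltings height}, Bull. Soc. Math. France 140 (2012).

\bibitem{Pyle} E. E. Pyle, \emph{Abelian varieties over $\Q$ with large endomorphism algebras and their simple components over $\overline\Q$}, Progr. Math. 224, Birkh\"auser, 2004.

\bibitem{Ribet} K. A. Ribet, \emph{Abelian varieties over $\Q$ and modular forms}, Progr. Math. 224, Birkh\"auser, 2004.

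\bibitem{Serre} J.-P. Serre, \emph{Modular forms of weight one and Galois representations}, in Algebraic Number Fields (Durham, 1975), Academic Press, 1977.

\bibitem{Silverberg} A. Silverberg, \emph{Fields of definition for homomorphisms of abelian varieties}, J. Pure Appl. Algebra 77 (1992).

\bibitem{SY} C. L. Stewart and K. Yu, \emph{On the $abc$ conjecture, II}, Duke Math. J. 108 (2001).

\end{thebibliography}

\end{document}
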